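\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Fractal free boundaries for fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Pu}{\mathcal{P}^{+}_{\lambda,\Lambda}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
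\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We consider non-negative solutions of the obstacle and dead-core problems
$$
F(D^2u)=u^{\mu}\chi_{\{u>0\}} \quad\mbox{in}\quad \R^N, \qquad 0\le\mu<1,
$$
where $F$ is uniformly elliptic. The free boundary $\partial\{u>0\}$ is known to be porous, so its Hausdorff dimension is less than $N$. We prove that no better bound holds for all such operators. In every dimension above an absolute threshold, and for every $\mu$, the free boundary can have Hausdorff dimension arbitrarily close to $N$, and the dead core can have infinite perimeter in a bounded set. For the obstacle problem, $\mu=0$, this happens with operators of class $C^\infty$. The equation has no dependence on the space variable, and the solutions are entire and self-similar.
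\end{abstract}

\section{Introduction}

\subsection{Statement of main results}

This paper concerns the size of the free boundary $\Gamma=\partial\{u>0\}$ for non-negative solutions of
\begin{equation}\label{Maineq}
F(D^2u)=u^{\mu}\chi_{\{u>0\}},\qquad 0\le \mu<1 .
\end{equation}
For $\mu=0$ this is the fully nonlinear obstacle problem. For $\mu>0$ it is a reaction-diffusion equation with strong absorption. In both cases we call $\{u=0\}$ the \textit{dead core}. The operator $F:\Sym(N)\to\R$ will satisfy the following conditions.
\begin{enumerate}
\item[{\bf (F1)}] [{\bf Uniform ellipticity}] $F(0)=0$, and there are $\Lambda\ge\lambda>0$ such that
$$
F(M)-F(M')\le \Pu(M-M')\quad\mbox{for all } M,M'\in\Sym(N).
$$
Here $\Pu(M)=\Lambda\tr M^+-\lambda\tr M^-$ is Pucci's maximal operator, and $M^\pm\ge0$ are the positive and negative parts of $M$.
\item[{\bf (F2)}] [{\bf Homogeneity and smoothness}] $F(tM)=tF(M)$ for $t\ge0$, and $F$ is of class $C^\infty$ outside the origin.
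\end{enumerate}

Solutions leave the dead core with the exponent
$$
\beta=\frac{2}{1-\mu},
$$
see Teixeira \cite{Tei} and, for a larger class of degenerate and singular operators, da Silva, Leit\~ao and Ricarte \cite{dSLR}. From the two-sided growth estimate one deduces that $\Gamma$ is porous, and hence \cite[Corollary 5.4]{dSLR} that
\begin{equation}\label{porous}
\mathcal H^{N-\xi}(\Gamma\cap\Omega')<\infty
\end{equation}
on compact subsets $\Omega'$ of the domain, for some $\xi>0$ depending on the structural constants. For the Laplacian one can take $\xi=1$. It is a basic question whether this remains so under (F1), that is, whether the free boundary is always a set of codimension one. Our main theorem says that it is not, and that \eqref{porous} is the correct general statement.

\begin{theorem}[{\bf Fractal free boundaries}]\label{ThmA}
There is an absolute constant $N_0$ with the following property. Let $N\ge N_0$, $0\le\mu<1$ and $0<\xi<1$. Then there exist an operator $F$ satisfying {\rm (F1)--(F2)}, a non-negative solution $u\in C^{1,1}_{\rm loc}(\R^N)$ of \eqref{Maineq} in $\R^N$, and a closed set $\Sigma\subset\Gamma$ containing the origin, such that:
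\begin{enumerate}
\item[(a)] $\dim_{\mathcal H}(\Sigma\cap B)>N-\xi$ for every ball $B$ centred on $\Sigma$;
\item[(b)] $\Gamma\setminus\Sigma$ is a $C^\infty$ hypersurface, and $u$ is $C^\infty$ in $\{u>0\}$;
\item[(c)] $u(r_0X)=r_0^{\beta}u(X)$ for some $r_0\in(0,1)$ and all $X\in\R^N$.
\end{enumerate}
The sets $\Gamma$ and $\Sigma$ can be taken independent of $\mu$.
\end{theorem}

A homogeneous nonlinear operator cannot be differentiable at the origin. In the obstacle problem this corner plays no role.

\begin{theorem}[{\bf Obstacle problem with a smooth operator}]\label{ThmB}
For $\mu=0$, the function $u$ of Theorem \ref{ThmA} also solves $F(D^2u)=\chi_{\{u>0\}}$ for an operator $F\in C^\infty(\Sym(N))$ satisfying {\rm (F1)}.
\end{theorem}

In the classical theory the free boundary can be singular only where the dead core is thin. Our examples have no such points.

\begin{theorem}[{\bf Thick dead cores of infinite perimeter}]\label{ThmC}
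For the solution of Theorem \ref{ThmA} there is $c>0$ such that:
\begin{enumerate}
\item[(a)] for all $X_0\in\Gamma$ and $r>0$, each of the sets $\{u=0\}\cap B_r(X_0)$ and $\{u>0\}\cap B_r(X_0)$ contains a ball of radius $cr$;
\item[(b)] in every ball centred on $\Sigma$, the smooth part $\Gamma\setminus\Sigma$ has infinite $\mathcal H^{N-1}$ measure, and the dead core has infinite perimeter;
\item[(c)] the set $\{0<u<t^\beta\}\cap B_1$ has Lebesgue measure at least $c\,t^{\xi}$ for all $0<t<1$.
\end{enumerate}
\end{theorem}

The proof gives $N_0<5\cdot10^6$, and we have made no effort to lower this number. The threshold does not depend on $\xi$ or $\mu$. By \eqref{porous}, the ratio $\Lambda/\lambda$ must tend to infinity as $\xi\to0$.

\subsection{Motivation and earlier work}

For $\Delta u=\chi_{\{u>0\}}$, the contact set has locally finite perimeter by Brezis and Kinderlehrer \cite{BK}. Caffarelli proved that $\Gamma$ has locally finite $\mathcal H^{N-1}$ measure \cite{C81}, and that it is regular near each point where the contact set has positive density \cite{C77}. The semilinear problem was studied by Alt and Phillips \cite{AP}, and the measure estimate for the $p$-Laplacian with $p>2$ is due to Lee and Shahgholian \cite{LS}. For convex fully nonlinear operators, the theory of regular points was developed by Lee \cite{Lee} when $\mu=0$ and by Wu and Yu \cite{WY} when $\mu>0$. Savin and Yu \cite{SY} described the singular set of the obstacle problem for convex operators with some smoothness. These results rest on a divergence structure or on convexity.

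Much less is known when both are absent. Besides the growth and porosity estimates of \cite{Tei,dSLR}, there is the recent theorem of Zahl \cite{Zahl}: for $F$ smooth and uniformly elliptic, flat free boundaries are smooth. That paper names the singular set as the next problem, and records that for $\mu=0$ its structure is completely open. The operators of Theorem \ref{ThmB} satisfy the hypotheses of \cite{Zahl}. Hence in that class the singular set can have larger dimension than the regular set, and it need not be contained in countably many Lipschitz hypersurfaces.

\subsection{An overview of the proof and its connections with other constructions}

Nadirashvili and Vl\u adu\c t \cite{NV1,NV2} found nonclassical solutions of $F(D^2u)=0$ by writing down the function first. If the differences $D^2u(X)-D^2u(X')$ are uniformly indefinite, an operator can be built afterwards. We follow this strategy. Their solutions, and the five-dimensional one in \cite{NTV}, are homogeneous and smooth outside one point. For $F$ of class $C^1$ with uniformly continuous derivative, Armstrong, Silvestre and Smart \cite{ASS} proved that interior singular sets have dimension less than $N$. Chu \cite{Chu} has recently shown that under uniform ellipticity alone this dimension cannot be bounded away from $N$. For linear equations, Le, Sun and Tran \cite{LST} have disproved interior $W^{1,1}$ estimates. None of these statements involves a sign constraint. Here the function must be non-negative, must vanish on the large set at the exact rate $\beta$, and must satisfy the overdetermined condition $u=|Du|=0$ along a hypersurface.

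The proof has two parts. In the first we build a sign-changing function $v$ that vanishes to an order $\alpha\in(1,2)$ on a Cantor set $\cK$ of dimension close to $N$. Its Hessian differences stay indefinite after multiplying the two Hessians by arbitrary positive numbers, and after restriction to any subspace of codimension four. The variables are split into complex blocks. At each step of the construction a few blocks are \textit{active}. In those, $v$ is pluriharmonic up to small errors, and its Hessian records the position of the point. In the other blocks the dependence is unrestricted, so we can divide a box into many boxes which fill a fixed fraction of it in those directions. The roles rotate, in such a way that any two steps have active blocks in common. Each term is switched on or off, in the active variables, only where another term dominates it. This last device comes from the counterexamples to unique continuation of Pli\'s \cite{Plis} and Miller \cite{Miller}.

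In the second part we take $u$ to be a multiple of $v_+^{\beta/\alpha}$, corrected in a thin layer along $\{v=0\}$. Composing $v$ with a function of one variable multiplies its Hessian by a scalar and adds a matrix of rank one. The estimate from the first part is designed to survive both changes. The free boundary of $u$ is the zero set of $v$, which contains $\cK$.

Section \ref{Sec2} collects three general lemmas. The function $v$ is constructed in Section \ref{Sec3} and the function $u$ in Section \ref{Sec4}. In Section \ref{Sec5} we build the operator and prove Theorems \ref{ThmA} and \ref{ThmB}. Section \ref{Sec6} contains the proof of Theorem \ref{ThmC} and some consequences.

\section{Background results}\label{Sec2}

By a solution of \eqref{Maineq} we mean a non-negative $u\in C^{1,1}_{\rm loc}$ that satisfies the equation almost everywhere. Our solutions satisfy it classically off $\Gamma$, and $Du=0$ on $\Gamma$. In particular they are viscosity solutions in the sense of \cite{dSLR}.

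We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and $M[\omega]=\sum M_{il}\,\omega_i\omega_l$ for a real or complex symmetric matrix $M$. The norm $\|\psi\|_{\Lip}$ is the sum of $\sup|\psi|$ and the Lipschitz constant of $\psi$. A function on $\Sym(N)$ is called \textit{homogeneous} if it is positively homogeneous of degree one. A Lipschitz function vanishing at $0$ satisfies (F1) exactly when its gradient lies almost everywhere between two positive multiples of the identity.

\begin{lemma}[{\bf General position}]\label{LemGen}
Let $l<D$, and let $\mathcal C\subset\CC^D$ be a finite union of images of polynomial maps $\CC^l\to\CC^D$. Suppose that $\mathcal C$ is invariant under multiplication by complex numbers. Then there are a complex subspace $E_0$ of dimension $D-l$ and $c>0$ such that
$$
|e+e'|\ge c\,(|e|+|e'|)\quad\mbox{for all } e\in E_0,\ e'\in\mathcal C .
$$
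\end{lemma}

\begin{proof}
The Zariski closure of $\mathcal C$ is an algebraic cone of dimension at most $l$, so a generic subspace $E_0$ of dimension $D-l$ meets it only at $0$. The unit sphere of $E_0$ is then at positive distance from $\mathcal C$. This gives $|e+e'|\ge c|e|$, and $|e'|\le|e+e'|+|e|$.
\end{proof}

\begin{lemma}[{\bf Rank-one matrices}]\label{LemTen}
Let $\psi$ be a bounded Lipschitz function on a set of vectors $Z$ whose first entry is $1$, and suppose that $\psi(Z)=0$ for $|Z|>R$. Then, for all vectors $G,G'$,
$$
\big|\,|G|\psi(Z)-|G'|\psi(Z')\,\big|\le (2+R)\,\|\psi\|_{\Lip}\,|G\otimes Z-G'\otimes Z'| .
$$
\end{lemma}

\begin{proof}
We may assume $|Z'|\le R$. Put $\Delta=G\otimes Z-G'\otimes Z'$. Its first column is $G-G'$, and $G\otimes(Z-Z')=\Delta-(G-G')\otimes Z'$. Thus $|G-G'|\le|\Delta|$ and $|G||Z-Z'|\le(1+R)|\Delta|$. The left side is at most $|G||\psi(Z)-\psi(Z')|+|G-G'||\psi(Z')|$.
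\end{proof}

The next lemma is a variant of the ellipticity criterion of \cite{NV1,NV2}.

\begin{lemma}[{\bf Extension to an elliptic operator}]\label{LemExt}
Let $\cS\subset\Sym(N)$ be a closed cone and let $\mathsf f:\cS\to\R$ be homogeneous. Assume that
\begin{enumerate}
\item[(i)] $\mathsf f(M)-\mathsf f(M')\le\Pu(M-M')$ for $M,M'\in\cS$;
\item[(ii)] on some conic neighbourhood of each $M_0\in\cS\setminus\{0\}$ there is a smooth homogeneous function that agrees with $\mathsf f$ on $\cS$ and has positive definite gradient at $M_0$.
\end{enumerate}
Then $\mathsf f$ extends to an operator $F$ satisfying {\rm (F1)--(F2)}, possibly with other ellipticity constants. Given $c>0$, one can change $F$ in $\{|M|<c\}$ into an operator of class $C^\infty(\Sym(N))$ satisfying {\rm (F1)}.
\end{lemma}

\begin{proof}
By (i) and the subadditivity of $\Pu$, the function
$$
F_0(M)=\inf_{M'\in\cS}\{\mathsf f(M')+\Pu(M-M')\}
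$$
is a finite homogeneous extension of $\mathsf f$ satisfying (F1). Glue the functions in (ii) by a partition of unity of degree zero, and call the result $F_1$. On $\cS\setminus\{0\}$ its gradient is a convex combination of their gradients, because they agree on $\cS$. So, if their domains are taken small, $F_1$ is smooth and uniformly elliptic in a conic neighbourhood of $\cS\setminus\{0\}$. For some $c_0>0$ we have $|F_1-F_0|\le C\dist(M,\cS)$ whenever $\dist(M,\cS)\le c_0|M|$.

Choose $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ near $0$, vanishing on $[c_0,\infty)$, with $|t\vartheta'(t)|\le\varepsilon$. Put $F_2=\vartheta F_1+(1-\vartheta)F_0$, where $\vartheta$ is evaluated at $\dist(M,\cS)/|M|$. The gradient of $F_2$ is within $C\varepsilon$ of a convex combination of $DF_1$ and $DF_0$. For small $\varepsilon$, therefore, $F_2$ is a homogeneous extension which satisfies (F1) and is smooth near $\cS\setminus\{0\}$.

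Let $\eta$ be a mollifier and $F_2^\varepsilon(M)=\int F_2(M+\varepsilon|M|M')\eta(M')\,dM'$. This function is homogeneous and smooth outside $0$. Its gradient is within $C\varepsilon$ of an average of gradients of $F_2$, and $|F_2^\varepsilon-F_2|\le C\varepsilon|M|$. Fix a smooth cutoff $\vartheta_1$ of degree zero, equal to $1$ near $\cS\setminus\{0\}$ and supported where $F_2$ is smooth. Then $F=\vartheta_1F_2+(1-\vartheta_1)F_2^\varepsilon$ has the required properties for small $\varepsilon$.

For the last claim, take a cutoff $\vartheta_2$ supported in $\{|M|<c\}$ and equal to $1$ near $0$, and use $F+\vartheta_2\big(F*\eta_\varepsilon-(F*\eta_\varepsilon)(0)-F\big)$ with $\varepsilon$ small.
\end{proof}

\section{A self-similar function with indefinite Hessian differences}\label{Sec3}

The construction depends on integers $k\ge5$, $m$, $K$, a small number $\delta>0$ and a large number $L$, chosen in this order. For the main theorems $k=5$. In this section, constants $c,C$ may depend on $k,m,K$, but \textit{not} on $\delta$ or $L$. Constants written $C_*$ may depend on all the parameters.

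\subsection{Blocks and the Cantor set}

To each unordered pair of distinct elements of $\Z_k$ attach three copies of $\CC^m$, called \textit{blocks}. Let $\mathcal B$ be the set of blocks, and let $\CC^n=\R^N$ be their product, so that $n=m|\mathcal B|$ and $N=2n$. We write $z_b$ for the component of $z$ in the block $b$. Let $\|z\|$ be the largest absolute value of a real coordinate of $z$, and put $Q_i=\{\|z\|\le i\}$.

A block is \textit{active for} $j\in\Z_k$ if its pair contains $j$, and \textit{passive for} $j$ otherwise. When $j$ is given we write $z=(x,y)$, with $x$ the active and $y$ the passive variables. There are $(1-2/k)N$ real passive variables.

Order each pair, with the only requirement that $j$ comes first in $\{j,j+1\}$. If $b$ is active for $j$, put $K_{j,b}=K^2$ when $j$ comes first in the pair of $b$, and $K_{j,b}=K$ otherwise. Thus
\begin{equation}\label{levels}
K_{j,b}=K^2\ \mbox{ and }\ K_{j+1,b}=K\quad\mbox{if $b$ is active for both $j$ and $j+1$.}
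\end{equation}
We take $K\ge5(N+3)$ and set
\begin{equation}\label{params}
\sigma=L^{-(N+3)},\qquad a=L^{-1}\sigma^{5/K}\ge L^{-2},\qquad r_0=L^{2-k}\sigma^{1/K+1/K^2}.
\end{equation}

Let $y_1,\dots,y_J$ be the points of the passive space with $\|y\|\le1/2$ whose real coordinates belong to $(20/L)\Z$. Their number does not depend on $j$, and $cL^{(1-2/k)N}\le J\le L^{(1-2/k)N}$. Let $\Psi_{j,\nu}$ be the affine map of $\CC^n$ given by
$$
z_b\mapsto\sigma^{-1/K_{j,b}}z_b\quad(b\mbox{ active for }j),\qquad y\mapsto L(y-y_\nu).
$$
For large $L$, the boxes $\Psi_{j,\nu}^{-1}(Q_6)$, $1\le\nu\le J$, are disjoint and lie in the interior of $Q_1$.

We also use a real parameter $\theta\in[0,1]$, whose purpose is to tell the boxes apart. Put $T_\nu\theta=(2\nu+\theta)/(3J)$. The intervals $T_\nu[0,1]\subset(0,1)$ are at distance at least $1/(3J)$ from each other.

A word $w$ in the letters $1,\dots,J$ has length $|w|$ and \textit{type} $j(w)=|w|\bmod k$. Given $(X,\theta)\in\CC^n\times[0,1]$, define
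$$
(z^\emptyset,\theta^\emptyset)=(X,\theta),\qquad (z^{w\nu},\theta^{w\nu})=(\Psi_{j(w),\nu}z^w,\,T_\nu\theta^w),
$$
and put $Q_i^w=\{X:\|z^w\|\le i\}$ and $r_w=r_0^{\lfloor|w|/k\rfloor}$. Each block is active for exactly two types, once with each exponent. Hence for $|w|=k$ the map $X\mapsto z^w$ is a dilation by $1/r_0$ followed by a translation. The set
$$
\cK=\bigcap_{g\ge0}\ \bigcup_{|w|=g}Q_3^w\subset Q_1
$$
is the union of $J^k$ disjoint copies of itself scaled by $r_0$. It is Lebesgue null, and by \cite{Hut}
$$
\dim_{\mathcal H}\cK=\frac{k\log J}{\log(1/r_0)}\ \longrightarrow\ \frac{(k-2)N}{k-2+(N+3)(K^{-1}+K^{-2})}\qquad(L\to\infty).
$$
Define $\alpha$ by $a^k=r_0^\alpha$, that is,
$$
\alpha=\frac{k\,\big(1+5(N+3)K^{-1}\big)}{k-2+(N+3)(K^{-1}+K^{-2})} .
$$
As $K\to\infty$, $\alpha$ tends to $k/(k-2)$. So, given $\xi$, we can fix $K$ such that for all large $L$
\begin{equation}\label{alphadim}
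1<\alpha<2\qquad\mbox{and}\qquad\dim_{\mathcal H}\cK>N-\xi .
\end{equation}

Finally, let $I_l=\{\theta^w:|w|=l,\ \theta\in[0,1]\}$. This is a union of $J^l$ disjoint closed intervals of total length $3^{-l}$, and $I_{l+1}\subset\inte I_l$. The set $\Theta=\bigcap_lI_l$ is compact and null, and $\Theta=\bigcup_\nu T_\nu\Theta$.

\subsection{Self-similar functions}

\begin{definition}
A smooth function $f$ on $(Q_3\setminus\cK)\times[0,1]$, possibly vector valued, \textit{has degree} $\tau$ if
$$
f(X,\theta)=r_0^{\tau}f(z^w,\theta^w)\quad\mbox{whenever } |w|=k \mbox{ and } X\in Q_3^w\setminus\cK .
$$
\end{definition}

The symbol $D$ always denotes derivatives in space, with $\theta$ fixed. It lowers the degree by one. A function of degree $\tau$ is $O(\dist(X,\cK)^\tau)$.

Fix smooth functions $\zeta_i:\R\to[0,1]$, equal to $1$ on $[-i,i]$, with compact support in $(-i-1,i+1)$. For a vector, $\zeta_i$ denotes the product over its real coordinates. Put
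$$
\bar\varphi_j=\zeta_4-\sum_\nu\zeta_4\circ\Psi_{j,\nu},\qquad\varphi_w=\bar\varphi_{j(w)}(z^w).
$$
The function $\bar\varphi_j$ is non-negative and is supported in $O_j=Q_5\setminus\bigcup_\nu\inte\Psi_{j,\nu}^{-1}(Q_4)$. The $\varphi_w$ form a partition of unity on $Q_3\setminus\cK$. At each point at most two of them are nonzero, and these have consecutive lengths. Define
$$
\rho_0=\sum_wr_w\varphi_w,\qquad Z^w=(1,\theta^w,z^w),\qquad\Upsilon=\Big(\sum_{j(w)=j}\varphi_wZ^w\Big)_{j\in\Z_k}.
$$
Then $\rho_0$ has degree $1$ and is comparable to $\dist(X,\cK)$, while $\Upsilon$ has degree $0$. The map $\Upsilon$ identifies the points that correspond to each other under self-similarity. Put
$$
\mathcal X=(\inte Q_3\setminus\cK)\times\inte I_k,\qquad\cM=\Upsilon(\mathcal X),\qquad\cM_0=\Upsilon(\mathcal X\cap\{\theta\in\Theta\}).
$$

\begin{lemma}\label{LemChart}
{\rm (a)} If $f$ has degree $\tau$, there are smooth functions $f_j$ on $O_j\times I_k$ such that
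\begin{equation}\label{chart}
f(X,\theta)=r_w^\tau f_{j(w)}(z^w,\theta^w)\quad\mbox{whenever }\theta\in I_k\mbox{ and }\varphi_w(X)>0 .
\end{equation}
{\rm (b)} $\cM$ is an embedded submanifold, $\Upsilon:\mathcal X\to\cM$ is a local diffeomorphism, and $\cM_0$ is compact. On $\mathcal X$, every function of degree $0$ is the composition of $\Upsilon$ with a smooth function on $\cM$.
\end{lemma}

\begin{proof}
(a) Let $j^*\in\{1,\dots,k\}$ represent $j$. Given $(z,\vartheta)\in O_j\times I_k$, there are a unique word $w$ of length $j^*$ and a unique $(X,\theta)\in(Q_3\setminus\cK)\times[0,1]$ with $(z^w,\theta^w)=(z,\vartheta)$. The word is constant on each interval of $I_k$. Define $f_j(z,\vartheta)=r_w^{-\tau}f(X,\theta)$. This gives the identity in \eqref{chart} for $1\le|w|\le k$, whenever $\theta^w\in I_k$. Self-similarity extends it to longer words and to the empty word.

(b) Consider the open subset of the target where the first entry of the $j$-th component is positive. By (a) with $f=\Upsilon$, the part of $\cM$ in this set is the image of an open set of points $(z,\vartheta)$ under the smooth map $f_j$. Dividing the $j$-th component by its first entry gives a smooth left inverse of $f_j$. So $(z,\vartheta)$ are coordinates on an embedded submanifold, and \eqref{chart} gives the assertions on $\Upsilon$ and on functions of degree $0$. By self-similarity, $\cM_0$ is the image of the compact set $\big(Q_3\setminus\bigcup_{|w|=k}\inte Q_3^w\big)\times\Theta$.
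\end{proof}

\subsection{The model polynomials}

For $j\in\Z_k$ and scalars $\theta,\phi$, put
$$
Z=(1,\theta,z)\in\CC^{n+2},\qquad G_j(z,\phi)=(\phi,g_1,\dots,g_n)\in\CC^{n+1}.
$$
Here $g_i=z_i^{K_{j,b}}$ if the coordinate $i$ belongs to a block $b$ active for $j$, and $g_i=0$ otherwise. For an $(n+1)\times(n+2)$ matrix $\Delta$, let $\Pi_b\Delta$ be obtained by setting to zero the rows and columns that correspond to coordinates of the block $b$. Then $\Pi_b(G_j\otimes Z)$ does not depend on $z_b$. Each entry is removed by at most two blocks, so
\begin{equation}\label{three}
|\Pi_{b_1}\Delta|+|\Pi_{b_2}\Delta|+|\Pi_{b_3}\Delta|\ge|\Delta|\quad\mbox{for distinct blocks }b_1,b_2,b_3 .
\end{equation}
The matrices of rank at most two are a polynomial image of $\CC^d$, with $d=4n+6$. Taking the quotient by the subspace of Lemma \ref{LemGen}, we get a complex linear map $\pi$ with values in $\CC^d$ such that
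\begin{equation}\label{pi}
|\pi\Delta|\ge c|\Delta|\quad\mbox{if }\operatorname{rank}\Delta\le2 .
\end{equation}

Let $\partial_b^2$ be the holomorphic Hessian in $z_b$. It takes values in the space $\Sym_m(\CC)$ of complex symmetric matrices. Let $\mathcal C_{j,b}$ be the set of all matrices
$$
\partial_b^2\sum_{b'\ne b}\mathsf l_{b'}\big(\pi\Pi_{b'}(G_j\otimes Z)\big),
$$
where the $\mathsf l_{b'}$ are arbitrary linear forms on $\CC^d$ and $(z,\theta,\phi)\in\CC^{n+2}$ is arbitrary.

\begin{lemma}\label{LemModel}
Let $m$ be large in terms of $k$ only. Then there are complex linear maps $\mathsf S_j:\CC^d\to\Sym_m(\CC)$, $j\in\Z_k$, with the following property. Let $b$ be a block, let the matrices $\Delta_j$ have rank at most two, and let
$$
S\in 2\sum_j\mathsf S_j\pi\Delta_j+\sum_j(\mathcal C_{j,b}+\mathcal C_{j,b}).
$$
Then every real subspace $E\subset\CC^m$ of real codimension at most $4$ contains a unit vector $\omega$ with $\re S[\omega]\ge c\sum_j|\Delta_j|$.
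\end{lemma}

\begin{proof}
Let $\mathcal C$ be the union over $b$ of the sets $\sum_j(\mathcal C_{j,b}+\mathcal C_{j,b})+\{\operatorname{rank}\le8\}$. Each of them is invariant under complex scalars, and is a polynomial image of $\CC^l$ with $l=2k(|\mathcal B|d+n+2)+8m$. The numbers $l$ and $d$ grow linearly in $m$ and do not depend on $K$. Choose $m$ so that
\begin{equation}\label{count}
l+kd\le m(m+1)/2 .
\end{equation}
Let $E_0\subset\Sym_m(\CC)$ be given by Lemma \ref{LemGen}, and choose the $\mathsf S_j$ so that $(e_j)_j\mapsto\sum_j\mathsf S_je_j$ is an injection of $(\CC^d)^k$ into $E_0$.

Let $\mathsf P$ be the orthogonal projection onto $E\cap iE$, a complex subspace of complex codimension at most $4$. The symmetric matrix $\mathsf P^TS\mathsf P-S$ has rank at most $8$. By Lemma \ref{LemGen} and \eqref{pi}, $|\mathsf P^TS\mathsf P|\ge c\sum|\Delta_j|$. So $|S[\omega]|\ge c\sum|\Delta_j|$ for some unit $\omega\in E\cap iE$. Multiplying $\omega$ by a phase makes $S[\omega]$ real and non-negative.
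\end{proof}

For $k=5$ we have $|\mathcal B|=30$, and \eqref{count} holds with $m=8\cdot10^4$. This gives $N=4.8\cdot10^6$, which is our $N_0$.

The model of type $j$ is the polynomial
$$
W_j(z,\theta,\phi)=\re\sum_{b\in\mathcal B}\Big(\mathsf S_j\pi\Pi_b\big(G_j(z,\phi)\otimes Z\big)\Big)[z_b].
$$
For fixed $\theta$ and $\phi$, its real Hessian in the block $b$ is the quadratic form
\begin{equation}\label{modelHess}
D_b^2W_j=\re\big(2\,\mathsf S_j\pi\Pi_b(G_j\otimes Z)+S'\big),\qquad S'\in\mathcal C_{j,b}.
\end{equation}
Indeed, the summand with index $b$ gives the first term, and the other summands give $S'$.

\subsection{The two-point estimate}

Let $L$ be so large that $\sigma<\delta<1$, and put
$$
\phi(z)=\delta-(\delta-\sigma)\zeta_1(z).
$$
Thus $\phi=\sigma$ on $Q_1$ and $\phi=\delta$ outside $Q_2$. For a word $w=w'\nu$, split $z^{w'}=(x,y)$ according to the type of $w'$, and define
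$$
\eta_w=\zeta_1(x)\,\zeta_5\big(L(y-y_\nu)\big)\Big(1-\sum_{\nu'}\zeta_3(z^{w\nu'})\Big).
$$
For the empty word omit the first two factors. Their product is supported in $Q_2^{w'}$, equals $1$ on $Q_5^w$, and has disjoint supports for different $\nu$. It follows that $\eta_w=1$ on the support of $\varphi_w$. It also follows that on
$$
\mathcal R^w=Q_3^w\setminus\bigcup_\nu Q_3^{w\nu}
$$
the only nonzero cutoffs are $\eta_w$ and at most one $\eta_{w\nu}$. The sets $\mathcal R^w$ form a partition of $Q_3\setminus\cK$. Define
\begin{equation}\label{defv}
v(X,\theta)=\sum_wa^{|w|}\,\eta_w\,W_{j(w)}\big(z^w,\theta^w,\phi(z^w)\big).
\end{equation}
On $Q_3^w$ only words beginning with $w$ contribute. Since $a^k=r_0^\alpha$, the function $v$ has degree $\alpha$.

\begin{proposition}[{\bf Two-point estimate}]\label{PropTwo}
Let $\delta$ be small, and then $L$ large. For every function $f$ of degree $\alpha-2$ there is $C_*=C_*(f)$ such that
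\begin{equation}\label{two}
|t_1f(\mathbf x_1)-t_2f(\mathbf x_2)|\le C_*\max_{\omega\in E,\ |\omega|=1}\big(t_1D^2v(\mathbf x_1)-t_2D^2v(\mathbf x_2)\big)[\omega]
\end{equation}
for all $\mathbf x_1,\mathbf x_2\in\mathcal X$, all $t_1,t_2\ge0$, and all real subspaces $E\subset\R^N$ of codimension at most $4$.
\end{proposition}

\begin{proof}
Write $G^w=G_{j(w)}(z^w,\phi(z^w))$, and set
$$
\mathsf L_j=\sum_{j(w)=j}r_w^{\alpha-2}\eta_w\,G^w\otimes Z^w,\qquad\Delta_j=t_1\mathsf L_j(\mathbf x_1)-t_2\mathsf L_j(\mathbf x_2).
$$
At any point the sum has at most one nonzero term, so $\Delta_j$ has rank at most two. We compare both sides of \eqref{two} with $\sum_j|\Delta_j|$.

\smallskip
\textit{Step 1: the left side.} Put $\psi_j=\bar\varphi_jf_j/|G_j(z,\phi(z))|$, with $f_j$ from Lemma \ref{LemChart}. Since $|G_j|\ge\sigma$, this is a Lipschitz function with compact support on $\CC^n\times I_k$. As $\eta_w\varphi_w=\varphi_w$,
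$$
f=\sum_w\varphi_wf=\sum_w r_w^{\alpha-2}\eta_w|G^w|\,\psi_{j(w)}(z^w,\theta^w).
$$
Lemma \ref{LemTen}, applied to each type, bounds the left side of \eqref{two} by $C_*\sum_j|\Delta_j|$.

\smallskip
\textit{Step 2: the errors caused by the cutoffs.} Let $b$ be active for $j$, and split $z=(x,y)$ according to $j$. Derivatives in the block $b$ do not act on functions of $y$. This leaves two kinds of error.

Let $\mathsf E'_{j,b}(z,\theta)$ be the sum of those terms of
$$
D_b^2\Big[W_j(z,\theta,\phi(z))+a\,\zeta_1(x)\sum_\nu\zeta_5\big(L(y-y_\nu)\big)W_{j+1}(\Psi_{j,\nu}z,T_\nu\theta,\delta)\Big]
$$
in which a derivative falls on $\phi$ or on $\zeta_1(x)$. It is supported in $\{\|z\|\le2,\ \|x\|\ge1\}$, where $|G_j|\ge1$. Since $W_j$ is affine in $\phi$, the first summand contributes at most $C\delta$ to $\|\mathsf E'_{j,b}\|_{\Lip}$. Next, each monomial of $W_{j+1}$ is an entry of $G_{j+1}$ times at most three variables. Under $\Psi_{j,\nu}$, each of these variables gains at most a factor $\sigma^{-1/K}$ when expressed in terms of $x$ and $L(y-y_\nu)$. By \eqref{levels}, the same is true of the entry of $G_{j+1}$. So, as a polynomial in $x$, $L(y-y_\nu)$ and $\theta$, the function $W_{j+1}(\Psi_{j,\nu}z,T_\nu\theta,\delta)$ has coefficients bounded by $C\sigma^{-4/K}$. The Lipschitz norm involves one more derivative, which costs at most a factor $L$. The terms with different $\nu$ have disjoint supports. Hence, by \eqref{params},
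\begin{equation}\label{E1}
\|\mathsf E'_{j,b}\|_{\Lip}\le C(\delta+aL\sigma^{-4/K})=C(\delta+\sigma^{1/K}).
\end{equation}

Define $\mathsf E''_{j+1,b}$ on $\CC^n\times I_1$ as follows: $\mathsf E''_{j+1,b}(z,T_\nu\theta)$ is the sum of those terms of
$$
D_b^2\Big[a^{-1}\big(1-\zeta_3(z)\big)W_j(\Psi_{j,\nu}^{-1}z,\theta,\sigma)\Big]
$$
in which a derivative falls on $\zeta_3$. It vanishes unless $3<\|z\|<4$, and there $|G_{j+1}(z,\phi(z))|\ge\delta$. By the definition of $\Psi_{j,\nu}$,
$$
G_j(\Psi_{j,\nu}^{-1}z,\sigma)=\sigma\,G_j(z,1).
$$
So $W_j(\Psi_{j,\nu}^{-1}z,\theta,\sigma)$ is a polynomial in $(z,\theta)$ with coefficients bounded by $C\sigma$. Passing from $(\nu,\theta)$ to the variable $T_\nu\theta$ costs a factor $CJ$ in the Lipschitz norm, both within one interval and between different intervals. Hence
\begin{equation}\label{E2}
\|\mathsf E''_{j+1,b}\|_{\Lip}\le CJ\sigma/a\le C/L .
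\end{equation}

If $b$ is passive for $j$, set $\mathsf E'_{j,b}=\mathsf E''_{j+1,b}=0$. For all $j$ and $b$ put
$$
\mathsf E_{j,b}=(\mathsf E'_{j,b}+\mathsf E''_{j,b})/|G_j(z,\phi(z))| .
$$
This function vanishes for $z\notin Q_4$. By \eqref{E1}, \eqref{E2} and the lower bounds for $|G_j|$ on the supports,
\begin{equation}\label{E3}
\|\mathsf E_{j,b}\|_{\Lip}\le C\varepsilon_0\ \mbox{ on }\CC^n\times I_1,\qquad\varepsilon_0=\delta+\sigma^{1/K}+\delta^{-2}L^{-1}.
\end{equation}

\smallskip
\textit{Step 3: the Hessian in an active block.} The $b$-component of $z^w$ is $X_b/\ell_{|w|}$ plus a constant. The lengths $\ell_g$ depend only on $g$ and on the pair of $b$, and $\ell_{g+k}=r_0\ell_g$. Therefore $a^{|w|}\ell_{|w|}^{-2}=\mathsf c_{j(w)}r_w^{\alpha-2}$, with weights $\mathsf c_j>0$ which are the same for the three blocks of a pair.

We claim that if $X\in\mathcal R^{w_0}$ and $b$ is active for $j(w_0)$, then
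\begin{equation}\label{blockHess}
D_b^2v=\sum_w\mathsf c_{j(w)}r_w^{\alpha-2}\eta_w\Big\{\re\big(2\,\mathsf S_{j(w)}\pi\Pi_b(G^w\otimes Z^w)+S'_w\big)+|G^w|\,\mathsf E_{j(w),b}(z^w,\theta^w)\Big\},
\end{equation}
with $S'_w\in\mathcal C_{j(w),b}$. Only $w_0$ and one word $w_0\nu$ contribute. Put $j=j(w_0)$. Freezing all the cutoffs and $\phi$ gives the first term in braces, by \eqref{modelHess}. Since $\|z^{w_0}\|\le3$, the first two factors of $\eta_{w_0}$ equal $1$ near $X$, and $\mathsf E''_{j,b}(z^{w_0},\cdot)=0$. Since $\|z^{w_0\nu}\|>3$, the last factor of $\eta_{w_0\nu}$ equals $1$ and $\phi(z^{w_0\nu})=\delta$ near $X$, and $\mathsf E'_{j+1,b}(z^{w_0\nu},\cdot)=0$. The remaining terms are exactly $\mathsf E'_{j,b}$, in the normalization of $w_0$, and $\mathsf E''_{j+1,b}$, in the normalization of $w_0\nu$. On their supports $\eta_{w_0}=1$ and $\eta_{w_0\nu}=1$, respectively. This proves \eqref{blockHess}.

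\smallskip
\textit{Step 4: the right side.} Let the space components of $\mathbf x_1,\mathbf x_2$ lie in $\mathcal R^{w_1},\mathcal R^{w_2}$. Choose a pair containing $j(w_1)$ and $j(w_2)$, and let $b$ be one of its three blocks. Then \eqref{blockHess} holds at both points. By Lemma \ref{LemTen} and \eqref{E3}, the restriction of $t_1D^2v(\mathbf x_1)-t_2D^2v(\mathbf x_2)$ to the block $b$ differs by at most $C\varepsilon_0\sum_j\mathsf c_j|\Delta_j|$ from $\re S$, where
$$
S\in2\sum_j\mathsf S_j\pi(\mathsf c_j\Pi_b\Delta_j)+\sum_j(\mathcal C_{j,b}+\mathcal C_{j,b}).
$$
Apply Lemma \ref{LemModel} to the intersection of $E$ with the block. It shows that the maximum in \eqref{two} is at least
$$
c\sum_j\mathsf c_j|\Pi_b\Delta_j|-C\varepsilon_0\sum_j\mathsf c_j|\Delta_j| .
$$
Average over the three blocks and use \eqref{three}. The maximum is at least $(c/3-C\varepsilon_0)\sum_j\mathsf c_j|\Delta_j|$. Since $c$ and $C$ do not depend on $\delta$ or $L$, the first factor is positive once $\delta$ is small and $L$ is large. With Step 1, this proves \eqref{two}.
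\end{proof}

All the parameters are now fixed. A small perturbation makes the zero set of $v$ regular.

\begin{lemma}[{\bf Regular zero set}]\label{LemReg}
There is a function $v$ of degree $\alpha$ which satisfies the conclusion of Proposition \ref{PropTwo} and has the following properties for every $\theta\in\Theta$:
\begin{enumerate}
\item[(a)] $v(\cdot,\theta)$ takes both signs on $\{\|X\|=5/2\}$;
\item[(b)] $Dv(\cdot,\theta)\ne0$ at every zero of $v(\cdot,\theta)$ in $\inte Q_3\setminus\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider \eqref{defv}. Let $b$ be passive for $0$, and let $X$ have $\|X_b\|=5/2$ and all other components zero. Then $v=\re S[X_b]$ with $S=\mathsf S_0\pi\big((\delta,0)\otimes(1,\theta,0)\big)$. This matrix is nonzero, because $\mathsf S_0$ is injective and \eqref{pi} holds. So (a) holds, and by compactness it holds uniformly in $\theta$.

For a $k$-tuple $\mathbf P=(P_j)$ of real affine functions on $\R^N$, put
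$$
h_{\mathbf P}=\sum_wr_w^\alpha\varphi_wP_{j(w)}(z^w).
$$
This function has degree $\alpha$ and is linear in $\mathbf P$. Applying \eqref{two} to $f=D^2h_{\mathbf P}$ shows that, for small $\mathbf P$, replacing $v$ by $v+h_{\mathbf P}$ reduces the maximum in \eqref{two} by at most one half. So $v+h_{\mathbf P}$ satisfies \eqref{two} and (a).

At every point some $\varphi_w$ is positive, and then $P_{j(w)}\mapsto(h_{\mathbf P},Dh_{\mathbf P})$ is invertible, the other $P_j$ being fixed. So the equations $v+h_{\mathbf P}=0$, $D(v+h_{\mathbf P})=0$ locally determine $P_{j(w)}$ as a smooth function of $X$, $\theta$ and the other $P_j$. These are $k(N+1)$ real variables, as many as in $\mathbf P$. Since $\Theta$ is null, the set of $\mathbf P$ for which (b) fails is a countable union of smooth images of null subsets of $\R^{k(N+1)}$. It is therefore null, and we choose a small $\mathbf P$ outside it.
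\end{proof}

\section{A non-negative function with the right growth}\label{Sec4}

From now on $v$ is the function of Lemma \ref{LemReg}, and constants may depend on it and on $\mu$. Note that
\begin{equation}\label{ab}
1<\alpha<\min\{2,\beta\}.
\end{equation}
We identify functions on $\cM$ with their compositions with $\Upsilon$. The operator $\rho_0D$ maps smooth functions on an open subset of $\cM$ to smooth functions on that subset, because $\rho_0D\Upsilon$ has degree $0$. We work on an open neighbourhood $\cM_1$ of $\cM_0$ with compact closure in $\cM$. We shrink it when needed, so that the smooth functions we introduce are smooth near its closure. They are then bounded and Lipschitz for the Euclidean distance.

\subsection{An adapted distance function}

By Lemma \ref{LemReg}, we may assume that $s_0=v/\rho_0^\alpha$ satisfies $\rho_0Ds_0\ne0$ on its zero set. This zero set is then a smooth hypersurface of $\cM_1$.

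\begin{lemma}\label{LemRho}
There is a function $\rho$, with $\rho/\rho_0$ smooth and positive on $\cM_1$, such that for $\psi=v/\rho^{\alpha-1}$ the function
$$
\mathcal E[\psi]=\psi\Delta\psi+(\beta-1)(|D\psi|^2-1)
$$
on $\cM_1$ vanishes to infinite order on $\{s_0=0\}$.
\end{lemma}

\begin{proof}
Near the hypersurface put $\mathsf d=s_0/|\rho_0Ds_0|$ and $\psi_1=\rho_0\mathsf d$. Then $\mathcal E[\psi_1]$ vanishes on the hypersurface. Suppose that $\mathcal E[\psi_l]=\mathsf d^l\mathsf e_l$ with $\mathsf e_l$ smooth. Adding $\rho_0g\,\mathsf d^{l+1}$ to $\psi_l$, with $g$ smooth, changes $\mathcal E$ by
$$
(l+1)(l+2\beta-2)\,g\,\mathsf d^l+O(\mathsf d^{l+1}).
$$
So we can choose $g$ such that the resulting function $\psi_{l+1}$ satisfies $\mathcal E[\psi_{l+1}]=O(\mathsf d^{l+1})$. By Borel's lemma there is $\psi$, with $\psi/\rho_0$ smooth, such that $(\psi-\psi_l)/\rho_0=O(\mathsf d^{l+1})$ for all $l$. Near the hypersurface, $\rho_0^{1-\alpha}v/\psi$ is smooth and positive. Define $\rho=(v/\psi)^{1/(\alpha-1)}$ there, and extend $\rho/\rho_0$ as a smooth positive function by means of a cutoff.
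\end{proof}

The following are smooth functions on $\cM_1$:
$$
s=\rho^{-\alpha}v,\quad P=\rho^{1-\alpha}Dv,\quad R=D\rho,\quad q=\rho Ds=P-\alpha sR,\quad A=\rho^{2-\alpha}D^2v,\quad\rho D^2\rho .
$$
On $\{s=0\}$ we have $q=D\psi$, so $|q|=1$ there. For $p_1,p_2\in\cM_1$ and $t_1,t_2\ge0$ write
$$
\cD=|t_1-t_2|+\max\{t_1,t_2\}\,|p_1-p_2| ,
$$
and use the indices $1,2$ for values at $p_1,p_2$. Every bounded Lipschitz function $g$ satisfies $|t_1g_1-t_2g_2|\le\|g\|_{\Lip}\cD$. Apply \eqref{two} to $f=\rho_0^{\alpha-2}(1,\Upsilon)$, with $t_i\rho^{2-\alpha}(\mathbf x_i)$ in place of $t_i$. Since $\rho/\rho_0$ and its reciprocal are bounded and Lipschitz, we obtain
\begin{equation}\label{star}
\cD\le C\max_{\omega\in E,\ |\omega|=1}(t_1A_1-t_2A_2)[\omega]\qquad\mbox{whenever }\operatorname{codim}E\le4 .
\end{equation}

\subsection{The profile}

Fix a smooth function $\varpi:\R\to[\beta/\alpha,\beta]$, equal to $\beta$ near $-\infty$ and to $\beta/\alpha$ on $[0,\infty)$, with $|\varpi'|+|\varpi''|$ small in terms of $\alpha$ and $\beta$. For small $\varepsilon>0$, define $H:(0,\infty)\to(0,\infty)$ by
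$$
\frac{sH'(s)}{H(s)}=\varpi\big(\log(s/\varepsilon)\big),\qquad H(s)=c_\beta s^\beta\ \mbox{ near }0,\qquad c_\beta^{1-\mu}\beta(\beta-1)=1 .
$$
Our solution is
\begin{equation}\label{defu}
u=\rho^\beta H(s)\ \mbox{ where }v>0,\qquad u=0\ \mbox{ elsewhere}.
\end{equation}
It is a constant multiple of $v^{\beta/\alpha}$ for $s\ge\varepsilon$, and it equals $c_\beta\psi_+^\beta$ near $\{s=0\}$.

We need three functions of $s$:
$$
e=\frac{\beta H}{H'}-\alpha s=s\Big(\frac\beta\varpi-\alpha\Big),\qquad
\kappa=\frac{H''}{H'}=\frac{\varpi-1+\varpi'/\varpi}{s},\qquad
f=\frac{H^\mu}{H'} .
$$
The following bounds hold with constants independent of $\varepsilon$. The function $e$ vanishes for $s\ge\varepsilon$, and $|e|\le C\varepsilon$, $|e'|\le C$. By \eqref{ab} and the choice of $\varpi$,
$$
\kappa\ge\frac cs,\qquad\frac{s\kappa'}{\kappa}\le-c,\qquad\frac{sf'}{f}=1-\frac{2\varpi}\beta-\frac{\varpi'}{\varpi}\le-c .
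$$
By scaling, $f(\varepsilon)$ is a fixed multiple of $1/\varepsilon$. So $\kappa\ge1$ and $f\ge1$ on $(0,\varepsilon]$ when $\varepsilon$ is small. For $0<s<\bar s$ we have $|e(s)-e(\bar s)|\le C\varepsilon\min\{1,\log(\bar s/s)\}$, and therefore
\begin{equation}\label{eslow}
|e(s)-e(\bar s)|\le C\varepsilon\min\Big\{1-\frac{\kappa(\bar s)}{\kappa(s)},\ 1-\frac{f(\bar s)}{f(s)}\Big\}.
\end{equation}

Differentiate \eqref{defu} twice and use $\beta\mu=\beta-2$. In $\{s>0\}$ this gives
$$
D^2u=\rho^{\beta-2}H'(s)\,Y,\qquad u^\mu=\rho^{\beta-2}H'(s)\,f(s),
$$
where
\begin{equation}\label{Y}
Y=A+e\,\rho D^2\rho+\kappa\,q\otimes q+(\beta-\alpha)(P\otimes R+R\otimes P)+\big((\beta-1)e-\alpha(\beta-\alpha)s\big)R\otimes R .
\end{equation}
Put $V=Y/f=D^2u/u^\mu$. For small $s>0$ we have $f=(\beta-1)/s$ and
\begin{equation}\label{V}
V=D\psi\otimes D\psi+\frac{\psi D^2\psi}{\beta-1},\qquad\tr V-1=\frac{\mathcal E[\psi]}{\beta-1}.
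\end{equation}
So $V$ extends smoothly across $\{s=0\}$, and $\tr V-1$ vanishes there to infinite order.

\begin{proposition}[{\bf Compatibility with Pucci's inequality}]\label{PropPucci}
If $\varepsilon$ is small, there are $\lambda,\Lambda,C>0$ with the following property. For $p_1,p_2\in\cM_1\cap\{s>0\}$ and $t_1,t_2\ge0$, the quantities
$$
M=t_1Y_1-t_2Y_2,\qquad h=t_1f_1-t_2f_2
$$
satisfy $h\le\Pu(M)$ and $\cD\le C|M|$.
\end{proposition}

\begin{proof}
Put $h_\pm=\max\{\pm h,0\}$ and $\mathcal T=\tr M^++h_-$. We first show that $\cD\le C\mathcal T$. Until this is done, constants do not depend on $\varepsilon$.

Let $E$ be the orthogonal complement of $P_1,R_1,P_2,R_2$. On $E$ only the first two terms of \eqref{Y} remain. By \eqref{star},
\begin{equation}\label{first}
\cD\le C\tr M^++C\varepsilon\cD+C\min\{t_1,t_2\}\,|e_1-e_2| .
\end{equation}
We claim that
\begin{equation}\label{claim}
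\min\{t_1,t_2\}\,|e_1-e_2|\le C\varepsilon(\mathcal T+\cD).
\end{equation}
The left side vanishes if $s_1=s_2$ or $\min\{s_1,s_2\}\ge\varepsilon$. Two cases remain.

Suppose that $s_2<s_1$ and $s_2<\varepsilon$. Then $f_2\ge\max\{1,f_1\}$, and
$$
t_2(f_2-f_1)=-h+(t_1-t_2)f_1\le h_-+f_2\cD .
$$
Dividing by $f_2$ and using \eqref{eslow}, we get \eqref{claim}.

Suppose that $s_1<s_2$ and $s_1<\varepsilon$. Then $\kappa_1\ge\max\{1,\kappa_2\}$, and $|q_1|\ge1/2$ if $\varepsilon$ is small. By \eqref{Y}, the function $Y-\kappa\,q\otimes q$ is bounded and Lipschitz uniformly in $\varepsilon$. Hence
$$
\tr M^+\ge\tr M\ge t_1\kappa_1|q_1|^2-t_2\kappa_2|q_2|^2-C\cD\ge\tfrac14t_1(\kappa_1-\kappa_2)-C(1+\kappa_2)\cD .
$$
Dividing by $\kappa_1$ and using \eqref{eslow}, we again get \eqref{claim}.

By \eqref{first} and \eqref{claim}, we can fix $\varepsilon$ so small that $\cD\le C\mathcal T$.

Constants may now depend on $\varepsilon$. By \eqref{V}, the function $\tr Y-f=f(\tr V-1)$ is smooth up to $\{s=0\}$, and so it is bounded and Lipschitz. Thus
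$$
|\tr M^+-\tr M^--h_++h_-|=|\tr M-h|\le C\cD\le C\mathcal T .
$$
It follows that, for some $C_0\ge1$,
$$
h_++\tr M^-\le C_0(\tr M^++h_-).
$$
If $h\ge0$ this says that $h\le C_0\tr M^+-\tr M^-$. If $h<0$ it says that $h\le\tr M^+-C_0^{-1}\tr M^-$. In both cases $h\le\Pu(M)$, with $\Lambda=C_0$ and $\lambda=1/C_0$. Exchanging the two points gives $|h|\le C|M|$. Therefore $\cD\le C\mathcal T\le C|M|$.
\end{proof}

\section{The operator: Proof of Theorems \ref{ThmA} and \ref{ThmB}}\label{Sec5}

Write $\cM_i^+=\cM_i\cap\{s\ge0\}$ for $i=0,1$. Every point of $\cM_1^+$ is a limit of points with $s>0$. So Proposition \ref{PropPucci} gives
\begin{equation}\label{PV}
t_1-t_2\le\Pu(t_1V_1-t_2V_2)\qquad(p_1,p_2\in\cM_1^+,\ t_1,t_2\ge0).
\end{equation}
Taking $t_2=0$ shows that $|V|\ge c$, and $V$ is bounded. Put $\mathbf n=V/|V|$. Use $\cD\le C|M|$ with $t_i=1/(f_i|V_i|)\ge cs_i$. This yields
\begin{equation}\label{inj}
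s(p_1)\,|p_1-p_2|\le C\,|\mathbf n(p_1)-\mathbf n(p_2)|\qquad(p_1,p_2\in\cM_1^+).
\end{equation}

\begin{proposition}\label{PropF}
There is an operator $F$ satisfying {\rm (F1)--(F2)} with $F(V)=1$ on $\cM_0^+$.
\end{proposition}

\begin{proof}
The cone $\cS=\{tV(p):t\ge0,\ p\in\cM_0^+\}$ is closed. By \eqref{PV}, the function $\mathsf f(tV(p))=t$ is well defined, even for $p\in\cM_1^+$, and satisfies (i) of Lemma \ref{LemExt}. We check (ii) at $M_0=V(p_0)$, where $p_0\in\cM_0^+$.

\smallskip
\textit{Case 1: $s(p_0)>0$.} By \eqref{inj}, $\mathbf n$ embeds a neighbourhood of $p_0$ in $\cM_1$. The cone $\cS'$ over its image is a smooth manifold. It contains all points of $\cS$ near the ray through $M_0$, again by \eqref{inj}. The function $\mathsf f$ is smooth on $\cS'$, and by \eqref{PV} its differential at $M_0$ is at most $\Pu$ on the tangent space. By the Hahn--Banach theorem, this differential extends to a linear form $M\mapsto\tr(\mathsf AM)$ which is at most $\Pu$ on all of $\Sym(N)$. Hence $\mathsf A\ge\lambda I$. Let $\Pi$ be the nearest-point projection onto $\cS'$. The function
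$$
\mathsf f(\Pi M)+\tr\big(\mathsf A(M-\Pi M)\big)
$$
is a smooth homogeneous local extension, and its gradient at $M_0$ is $\mathsf A$.

\smallskip
\textit{Case 2: $s(p_0)=0$.} The function $g=(\tr V-1)/|V|$ vanishes to infinite order on $\{s=0\}$. We construct $\tilde g\in C^\infty(\Sym(N))$ such that $\tilde g\circ\mathbf n=g$ on $\cM_0^+$, and such that $\tilde g$ and $D\tilde g$ vanish on $\mathbf n(\cM_0\cap\{s=0\})$. Then $\tr M-|M|\tilde g(M/|M|)$ agrees with $\mathsf f$ on $\cS$ and has gradient $I$ at $M_0$, as required.

Let $p\in\cM_0$ with $s=s(p)>0$. By \eqref{inj}, the singular values of $d\mathbf n(p)$ are at least $cs$. Let $\mathsf P$ be the orthogonal projection onto its range. The derivatives of $\mathbf n$ are bounded. So, by the inverse function theorem, there are $c_1,c_2>0$ independent of $p$ such that $\mathsf P\circ\mathbf n$ is a diffeomorphism on
$$
\mathcal U_p=\{p'\in\cM:|p'-p|<c_1s\}\subset\cM_1\cap\{s/2<s(\cdot)<2s\},
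$$
and $\iota_p=(\mathsf P\circ\mathbf n|_{\mathcal U_p})^{-1}\circ\mathsf P$ is defined on the ball $B^p\subset\Sym(N)$ with centre $\mathbf n(p)$ and radius $c_2s^2$. Each derivative of $\iota_p$ is bounded by a constant times a power of $1/s$. Hence each derivative of $g\circ\iota_p$ is $O(s^l)$ for every $l$. If $c_2$ is small, \eqref{inj} shows that
\begin{equation}\label{sheet}
p'\in\cM_1^+,\ \ \mathbf n(p')\in B^p\quad\Longrightarrow\quad p'\in\mathcal U_p\ \mbox{ and }\ \iota_p(\mathbf n(p'))=p' .
\end{equation}

For each dyadic range $2^{-l-1}<s\le2^{-l}$, choose $O(2^{Cl})$ points $p\in\cM_0$ in that range such that the balls $\frac12B^p$ cover the image under $\mathbf n$ of that part of $\cM_0$. List all these points as $p^1,p^2,\dots$, in order of increasing $l$. Let $\vartheta_i$ be a standard cutoff with compact support in $B^{p^i}$, equal to $1$ on $\frac12B^{p^i}$, and set
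$$
\tilde g=\sum_i\vartheta_i\prod_{i'<i}(1-\vartheta_{i'})\cdot g\circ\iota_{p^i}.
$$
At level $l$, the number of terms and each derivative of the cutoff factors grow at most like a power of $2^l$. So the series converges with all its derivatives. By \eqref{sheet}, $\tilde g\circ\mathbf n=g$ on $\cM_0\cap\{s>0\}$. Also by \eqref{sheet}, every term vanishes near each point of $\mathbf n(\cM_0\cap\{s=0\})$. Thus $\tilde g$ has the required properties, and Lemma \ref{LemExt} applies.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThmA}}]
Take $k=5$, and first let $N=N_0$. For $\theta\in\Theta$, consider the function $u=u(\cdot,\theta)$ of \eqref{defu} in $\inte Q_3$, with $u=v=0$ on $\cK$. It is smooth in $\{u>0\}=\{v>0\}$, where
$$
F(D^2u)=u^\mu F(V)=u^\mu .
$$

By Lemma \ref{LemReg}(b), the set $\{v=0\}\setminus\cK$ is a smooth hypersurface across which $v$ changes sign. On each cube $Q_3^w$ with $|w|\in k\mathbb N$, the function $v$ is a rescaled copy of $v(\cdot,\theta^w)$, and $\theta^w\in\Theta$. By Lemma \ref{LemReg}(a), $v$ takes both signs in every neighbourhood of each point of $\cK$. Hence
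$$
\Gamma=\{v=0\}\supset\cK .
$$
This set is Lebesgue null and does not depend on $\mu$.

Near $\Gamma\setminus\cK$ we have $u=c_\beta\psi_+^\beta$, and off $\cK$ we have $u+\rho|Du|\le C\rho^\beta$. So $u$ is $C^1$, and $Du=0$ on $\{u=0\}$. Since $|D^2u|\le Cu^\mu$ in $\{u>0\}$, the gradient is Lipschitz. As $F(0)=0$, equation \eqref{Maineq} holds classically off $\Gamma$.

Fix a word $w$ of length $k$. Let $\theta\in\Theta$ be the fixed point of $\theta\mapsto\theta^w$, and let $X_*\in\cK$ be the fixed point of $X\mapsto z^w$. Then
$$
u\big(X_*+r_0(X-X_*)\big)=r_0^\beta u(X)\quad\mbox{for }X\in\inte Q_3 .
$$
This identity extends $u$ to $\R^N$, and the extension solves \eqref{Maineq} because $F$ is homogeneous. Let $\Sigma$ be the union of the dilates of $\cK$ about $X_*$ by the factors $r_0^{-l}$, $l\ge0$. Then $\Sigma\cap Q_3=\cK$, so $\Sigma$ is closed. Every ball centred on $\Sigma$ contains a copy of $\cK$ lying in $\Sigma$. After moving $X_*$ to the origin, (a) follows from \eqref{alphadim}, and (b) and (c) have been shown.

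For $N>N_0$, let $u$ be independent of the additional variables. Regard $\cS$ as a cone in $\Sym(N)$. The function $F(M')+\tr M''$, where $M'$ and $M''$ are the diagonal blocks of $M$, satisfies (F1), is homogeneous, and is smooth near $\cS\setminus\{0\}$. So Lemma \ref{LemExt} applies in $\Sym(N)$, and gives an operator satisfying (F1)--(F2) there.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThmB}}]
For $\mu=0$ we have $|D^2u|=|V|\ge c$ in $\{u>0\}$, and $D^2u=0$ in the interior of the dead core. So $u$ remains a solution when $F$ is changed in $\{0<|M|<c\}$, and the last assertion of Lemma \ref{LemExt} applies.
\end{proof}

\section{Consequences and further results}\label{Sec6}

\begin{proof}[{\bf Proof of Theorem \ref{ThmC}}]
All three properties pass to cylinders, so let $N=N_0$. We use the coordinates of Section \ref{Sec3}. By Lemma \ref{LemReg} and the compactness of $\Theta$, the following holds uniformly in $\theta\in\Theta$. Each of the sets $\{v>0\}$ and $\{v<0\}$ contains a ball of radius $c$ in $Q_3$. Moreover, $v$ has a zero on the connected set $\{\|X\|=5/2\}$, with $|Dv|\ge c$ there. By self-similarity, for every word with $|w|=kl$,
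\begin{equation}\label{copies}
\begin{gathered}
\mbox{$\{v>0\}\cap Q_3^w$ and $\{v<0\}\cap Q_3^w$ contain balls of radius $cr_0^l$,}\\
\mathcal H^{N-1}\big(Q_3^w\cap\Gamma\setminus\cK\big)\ge c\,r_0^{l(N-1)} .
\end{gathered}
\end{equation}

(a) After a dilation about $X_*$, we may assume that $B_r(X_0)\subset Q_2$. Put $\mathsf d=\dist(X_0,\cK)$. If $\mathsf d\le r/2$, then $B_r(X_0)$ contains a cube $Q_3^w$ with $|w|=kl$ and $r_0^l\ge cr$, and \eqref{copies} applies. If $\mathsf d>r/2$, then $|Dv(X_0)|\ge c\,\mathsf d^{\alpha-1}$, while $|D^2v|\le C\mathsf d^{\alpha-2}$ in $B_{r/4}(X_0)$. Taylor's formula gives the two balls.

(b) Put $\mathsf D=\dim_{\mathcal H}\cK>N-\xi$. For large $l$, a fixed ball centred on $\cK$ contains at least $cJ^{kl}=cr_0^{-l\mathsf D}$ disjoint cubes $Q_3^w$ with $|w|=kl$. By \eqref{copies}, the smooth part of $\Gamma$ in this ball has measure at least $cr_0^{l(N-1-\mathsf D)}$. This tends to infinity with $l$. The dead core lies on exactly one side of this hypersurface, so its perimeter is infinite. Balls centred elsewhere on $\Sigma$ are handled by dilation.

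(c) Choose $l$ with $r_0^l$ comparable to a small multiple of $t$. Then $u<t^\beta$ on the cubes counted in (b). By \eqref{copies}, their intersections with $\{u>0\}$ have total measure at least $cr_0^{l(N-\mathsf D)}\ge ct^\xi$.
\end{proof}

Our operators belong to the class considered in \cite{dSLR}: take the degeneracy exponent $\gamma=0$, no drift, and Thiele modulus equal to $1$. This gives the following converse to \eqref{porous}.

\begin{corollary}[{\bf Sharpness of the porosity estimate}]
Let $N\ge N_0$ and $0\le\mu<1$. Let $\xi^*(\Lambda/\lambda)$ be the infimum of $N-\dim_{\mathcal H}\Gamma$ over all solutions of \eqref{Maineq}, where $F$ satisfies {\rm (F1)--(F2)} with constants $\lambda,\Lambda$. Then $\xi^*>0$, and $\xi^*\to0$ as $\Lambda/\lambda\to\infty$.
\end{corollary}

\begin{proof}
Positivity is \eqref{porous}. The function $\xi^*$ is non-increasing, and by Theorem \ref{ThmA} it takes arbitrarily small values.
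\end{proof}

\begin{remark}[{\bf Singular absorption}]
Section \ref{Sec4} and Proposition \ref{PropF} use $\mu$ only through \eqref{ab} and the identity $\beta\mu=\beta-2$. For $-1<\mu<0$, one obtains \eqref{ab} by choosing $k$ with $k/(k-2)<\beta$ and then $K$ large. The same construction therefore gives a non-negative $u\in C^1(\R^N)$ which solves $F(D^2u)=u^\mu$ classically in $\{u>0\}$ and has $\dim_{\mathcal H}\Gamma>N-\xi$. In this range the threshold $N_0$ depends on $\mu$.
\end{remark}

\begin{remark}[{\bf What is not covered}]
We do not know the lowest dimension in which Theorem \ref{ThmA} holds. The proof also does not treat the equation $|Du|^\gamma F(D^2u)=u^\mu\chi_{\{u>0\}}$ with $\gamma\ne0$, because our function $u$ may have critical points in $\{u>0\}$.
\end{remark}

\end{document}
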